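\documentclass{amsart}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\providecommand{\NN}{\mathbb{N}}
\providecommand{\ZZ}{\mathbb{Z}}
\providecommand{\QQ}{\mathbb{Q}}
\providecommand{\RR}{\mathbb{R}}
\providecommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\irr}{Irr}
\DeclareMathOperator{\ro}{RO}
\DeclareMathOperator{\ucp}{UCP}
\DeclareMathOperator{\mat}{Mat}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Spaces of irreducible $\ast$-representations]
{A classification theorem for spaces of irreducible $\ast$-representations and a problem of Dixmier}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The points of noncommutative real algebraic geometry are irreducible
$\ast$-representations. Dixmier asked whether the space of these points is the same
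for all separable simple $C^\ast$-algebras which are not of type I.
We prove that it is, even topologically, after the removal of meagre sets.
More generally, we classify these spaces up to meagre sets for all separable unital antiliminal
$C^\ast$-algebras, and we classify the injective envelopes of these algebras.
We then show that the meagre sets cannot be dispensed with:
Dixmier's problem, in its formulation by Borel mappings, has a negative answer.
In particular, the unitary dual of a nonabelian free group
is not Borel reducible to that of any countable amenable group.
\end{abstract}

\maketitle

\section{Introduction}

Cimpri\v{c} \cite{cim} proposed irreducible $\ast$-representations as the points of
noncommutative real algebraic geometry. He also showed that the points of an archimedean
quadratic module are those of a $C^\ast$-algebra. We ask how much the space of
points depends on the ring. For simple $C^\ast$-algebras the question goes back to Dixmier in 1967;
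see \cite{ell,eff,tho}. We will
\begin{itemize}
\item classify the spaces of points of separable antiliminal $C^\ast$-algebras up to meagre sets,
and find that all simple ones have the same space,
\item show that, with no points removed, two simple $C^\ast$-algebras which are not of type I
can have spectra which are not Borel isomorphic.
\end{itemize}

By Glimm's theorem \cite{gli}, the irreducible representations of a separable $C^\ast$-algebra
can be classified by real numbers in a Borel way exactly when it is of type I.
Otherwise not even countable structures suffice as invariants \cite{klp,far}.
Elliott \cite{ell} proved that the spectra of all separable AF-algebras which are not of type I are
Borel isomorphic. Thomas \cite{tho} explains why the same holds for the duals
of countable amenable groups not of type I, and asks whether the dual of a free group is more complicated.
Separability is essential in this circle of questions \cite{aw,tan}.

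There is also a consequence outside representation theory. All infinite-dimensional
simple separable unital $C^\ast$-algebras, nuclear or not, turn out to have the same injective envelope
\cite{ham1} and the same regular $\sigma$-completion \cite{wri1}.

We begin with the commutative case, which is classical and will be used later.
The points of an archimedean quadratic module on a countable commutative ring form a compact
metrizable space. Write $\ro(X)$ for the Boolean algebra of regular open subsets
of a topological space $X$.

\begin{thm}
\label{comm}
Let $X$ and $Y$ be compact metrizable spaces.
\begin{enumerate}
\item They have homeomorphic dense $G_\delta$ subsets if and only if $\ro(X) \cong \ro(Y)$.
\item If both are uncountable, then they are Borel isomorphic.
\end{enumerate}
\end{thm}

\begin{proof}
Assertion (2) is Kuratowski's theorem \cite{kec}. One half of (1) holds because a dense subspace has
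the same regular open algebra as the whole space. Conversely, identify $\ro(X)$ with $\ro(Y)$
and pick a countable subalgebra $\mathcal{A}$ which contains a base of $X$ and a base of $Y$.
The points of $X$ which lie on the boundary of no member of $\mathcal{A}$ form a dense $G_\delta$ set $X_0$.
The mapping $x \mapsto \{U \in \mathcal{A} \colon x \in U\}$ embeds $X_0$ densely
into the Stone space of $\mathcal{A}$. Its image is Polish, hence $G_\delta$.
Do the same for $Y$ and intersect the two images.
\end{proof}

In the noncommutative case the first assertion survives and the second does not.
From now on all $C^\ast$-algebras are complex and unital, and subalgebras contain the unit.
Let $A$ be separable and $H = \ell^2$. Write $\irr(A)$ for the space of unital irreducible representations of $A$
on $H$ with the topology of pointwise strong convergence. The unitary group $U(H)$ acts on it by conjugation.
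Write $P(A)$ for the space of pure states, $\sim$ for unitary equivalence,
and $\hat{A} = P(A)/{\sim}$ for the spectrum.

Recall that $A$ is \textit{antiliminal} if it has no nonzero liminal ideal.
We call $A$ and $B$ \textit{generically isomorphic} if there is a $U(H)$-equivariant homeomorphism
between invariant dense $G_\delta$ subsets of $\irr(A)$ and $\irr(B)$. This is an equivalence relation.

\begin{thm}
\label{main1}
Every separable antiliminal $C^\ast$-algebra is generically isomorphic to
$\mathcal{C}(\Omega) \otimes M_{2^\infty}$ for some compact metrizable space $\Omega$,
where $M_{2^\infty}$ is the CAR algebra.
For separable antiliminal $A$ and $B$ the following are equivalent:
\begin{enumerate}
\item $\ro(\hat{A}) \cong \ro(\hat{B})$,
\item $A$ and $B$ are generically isomorphic,
\item $A$ and $B$ have isomorphic regular $\sigma$-completions,
\item $A$ and $B$ have isomorphic injective envelopes.
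\end{enumerate}
These properties hold whenever $A$ and $B$ are prime, and in particular
when they are simple.
\end{thm}

We say that $\hat{A}$ is \textit{Borel reducible} to $\hat{B}$ if some injection
$\hat{A} \to \hat{B}$ is induced by a Borel mapping $P(A) \to P(B)$. The spectra are
\textit{Borel isomorphic} if a bijection between them and its inverse are both induced in this way.
As in \cite{tho}, we understand Dixmier's problem in this sense.

\begin{thm}
\label{main2}
None of the following is Borel reducible to the spectrum of a separable nuclear $C^\ast$-algebra:
\begin{enumerate}
\item the spectrum of the simple algebra $\mathcal{C}(\SL_3(\ZZ_2)) \rtimes_r \SL_3(\ZZ)$,
where $\ZZ_2$ is the ring of $2$-adic integers,
\item the unitary dual of a countable nonabelian free group,
\item the unitary dual of $(\ZZ/2) \wr \Gamma$, where $\Gamma$ is any countable nonamenable group.
\end{enumerate}
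In particular, the algebra in {\rm(1)} and $M_{2^\infty}$ are separable, simple and not of type I,
but their spectra are not Borel isomorphic.
\end{thm}

The model for Theorem \ref{main1} is the uniqueness theorem for generic dynamics of
Sullivan, Weiss and Wright \cite{sww}. The model for Theorem \ref{main2} is the use of strong ergodicity
against hyperfinite equivalence relations \cite{js,hk}. We prove Theorem \ref{main1} in Sections
\ref{fields} and \ref{large}, and Theorem \ref{main2} in Section \ref{gap}.
In Section \ref{comments} we show that sequences modulo $\ell^p$ cannot classify even the
points of $M_{2^\infty}$.

\section{Spaces of points, definition and examples}
\label{defs}

Let $M$ be an archimedean quadratic module on a countable $\ast$-ring $R \supseteq \QQ$.
Let $A$ be the complexification of the real $C^\ast$-algebra $R_M$ of \cite[Section 3]{cim}.
It is separable. By \cite[Section 4]{cim}, the irreducible $M$-positive representations
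of $R$ correspond to the irreducible representations of $A$, and the correspondence respects pointwise convergence.
Therefore we can work with $C^\ast$-algebras throughout.

A family of representations is \textit{faithful} if its kernels have zero intersection.
Write $S(A)$ for the state space and $\omega_\xi$ for the vector state of $\xi$. A \textit{slice} is a set
$$S(h,\delta) = \{\psi \in S(A) \colon \psi(h) > 1-\delta\}, \qquad h \ge 0, \ \Vert h \Vert = 1, \ 0 < \delta < 1.$$
Every slice is open and contains a pure state. The next two lemmas are standard.

\begin{lem}
\label{std}
Let $A$ be a separable $C^\ast$-algebra.
\begin{enumerate}
\item The spaces $P(A)$ and $\irr(A)$ are Polish. On $\irr(A)$ pointwise weak and pointwise strong convergence agree.
The natural mappings of $P(A)$ and $\irr(A)$ onto their images in $\hat{A}$ are continuous and open.
In particular, every faithful invariant subset of $\irr(A)$ is dense.
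\item The slices containing a pure state form a neighbourhood base of it in $S(A)$.
\item Let $\xi \in H$ be a unit vector and $\pi_k, \pi \in \irr(A)$. If
$\omega_\xi \circ \pi_k \to \omega_\xi \circ \pi$, then $u_k \pi_k u_k^* \to \pi$ for some unitaries $u_k$ which fix $\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) see \cite[Sections 3.4, 3.5, 3.7]{dix} and \cite[Section 4.3]{ped}.

Let $\phi$ be pure with left kernel $L$, and let $1-h$ be a strictly positive contraction in $L \cap L^*$.
Then $\phi$ is the only state with value $1$ at $h$, and (2) follows by compactness.

For (3) pick $b_1 = 1, b_2, \ldots \in A$ such that the vectors $\pi(b_j)\xi$ form an orthonormal basis of $H$.
Each entry of the Gram matrix of $(\pi_k(b_j)\xi)_j$ tends to the corresponding entry of the identity matrix.
Orthonormalizing slowly growing initial segments, we get unitaries $u_k$ with $u_k \xi = \xi$ and
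$u_k \pi_k(b_j)\xi \to \pi(b_j)\xi$ for every $j$. The matrix coefficients of $u_k \pi_k(a) u_k^*$ then
converge to those of $\pi(a)$.
\end{proof}

\begin{lem}
\label{anti}
Let $A$ be separable and antiliminal. Then every dense subset of $\irr(A)$ is faithful.
If $0 \ne b \ge 0$, then the rank of $\pi(b)$ has no finite bound on any faithful family of representations.
\end{lem}

\begin{proof}
The common kernel of $\irr(A)$ has only finite-dimensional irreducible representations,
so it is liminal, hence zero. A dense subset has the same common kernel.
If the rank of $\pi(b)$ is at most $n$ on a faithful family, then $\overline{bAb}$ satisfies the polynomial
identities of $\mat_n(\CC)$. So $b$ has finite rank in every irreducible representation and generates a liminal ideal.
\end{proof}

\begin{ex}
An infinite-dimensional simple unital $C^\ast$-algebra is prime and antiliminal.
Hence Theorem \ref{main1} applies to UHF algebras, irrational rotation algebras, Cuntz algebras and
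the reduced algebras of countable nonabelian free groups.
\end{ex}

\begin{ex}
\label{groups}
Let $G$ be a countable group, $R = \QQ[G]$, and $M$ the set of sums of hermitian squares. Then $A = C^*(G)$.
The algebra $C^*(F_2)$ is primitive and has no nontrivial projections \cite{choi}, so it is prime and antiliminal.
If $G \ne 1$ is amenable and its nontrivial conjugacy classes are infinite, then $C^*(G)$ has a faithful
$\mathrm{II}_1$ factor representation, so it is prime and antiliminal too.
By Theorems \ref{main1} and \ref{main2}, the duals of $G$ and $F_2$ agree outside meagre sets but are not Borel isomorphic.
\end{ex}

\begin{ex}
\label{cross}
Let a countable group $\Gamma$ act on a compact metrizable space $K$, and let $A = \mathcal{C}(K) \rtimes_r \Gamma$.
Write $\phi_x$ for the canonical expectation onto $\mathcal{C}(K)$ followed by evaluation at $x \in K$.
The mapping $x \mapsto \phi_x$ is continuous. If $x$ has trivial stabilizer, the GNS representation of $\phi_x$
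is the natural one on $\ell^2(\Gamma x)$. There $\mathcal{C}(K)$ is weakly dense in the diagonal algebra and
its joint point spectrum is $\Gamma x$. Hence $\phi_x$ is pure, and for two such points
$\phi_x \sim \phi_y$ if and only if $\Gamma x = \Gamma y$.
\end{ex}

\section{The $C^\ast$-algebra of generic fields}
\label{fields}

In this section $A$ is separable and antiliminal. ``Almost all'' means ``all outside a meagre set''.

The representation theorems of \cite{fuji,cim} use uniformly continuous equivariant
mappings on the space of points. We use Borel ones. A \textit{field} is a bounded mapping
$x \colon \irr(A) \to L(H)$ with Borel matrix coefficients such that $x(u\pi u^*) = u x(\pi) u^*$ for all $u \in U(H)$.
Write $\FF = \FF(A)$ for the $C^\ast$-algebra of fields modulo those which vanish for almost all $\pi$.
Thus $\Vert x \Vert$ is the least $t$ such that $\Vert x(\pi) \Vert \le t$ for almost all $\pi$.
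Generically isomorphic algebras have isomorphic algebras $\FF$.
By Lemma \ref{anti}, evaluation embeds $A$ into $\FF$.

If countably many relations between fields hold in $\FF$, then they hold pointwise outside
an invariant meagre Borel set. So spectral projections, polar decompositions, meets of projections and
strong limits of bounded sequences can be formed pointwise. In particular, every bounded increasing sequence in
$\FF$ has a supremum. The Schr\"oder-Bernstein theorem for projections holds too, since its proof uses only countable sums.
For a projection $p \in \FF$ write $z(p)$ for the characteristic function of $\{\pi \colon p(\pi) \ne 0\}$.
This is a central projection.

The construction is a variant of Wright's \cite{wri1}, and Lemma \ref{proj} below corresponds to
his theorem on factors of type III \cite{wri2}. We give direct proofs.

Let us call a subalgebra $D$ of a $C^\ast$-algebra $C$ \textit{large} if for every positive
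$c \in C$ of norm one and every $\epsilon > 0$ there is a positive $d \in D$ of norm one with
$\Vert (1-c)d \Vert < \epsilon$.

\begin{lem}
\label{base}
$A$ is large in $\FF$.
\end{lem}

\begin{proof}
Represent $c$ by a field of positive contractions. Fix a unit vector $\xi \in H$
and a countable strongly dense subgroup $G$ of $U(H)$. Write
$$E = \{\pi \colon \Vert (1-c(\pi))\xi \Vert < \epsilon\}.$$
The $G$-translates of $E$ cover the nonmeagre set $\{\pi \colon \Vert c(\pi) \Vert > 1-\epsilon\}$,
so $E$ is nonmeagre. Let $O$ be the largest open set such that $O \setminus E$ is meagre.
It is nonempty, and it is invariant under the unitaries which fix $\xi$. By assertions (2) and (3) of Lemma \ref{std},
there is a slice $S(h,\delta)$ such that $\omega_\xi \circ \pi \in S(h,\delta)$ implies $\pi \in O$.

For almost all $\pi$, no $u^* \pi u$ with $u \in G$ lies in $O \setminus E$.
Fix such a $\pi$. The implication
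$$\langle \pi(h)\eta,\eta \rangle > 1-\delta \ \Longrightarrow \ \Vert (1-c(\pi))\eta \Vert \le \epsilon$$
holds for $\eta \in G\xi$, and by density for all unit vectors $\eta$.
Put $a = \delta^{-1}(h-1+\delta)_+$, which has norm one. Every unit vector in the range of $\pi(a)$
satisfies the hypothesis of the implication. Therefore $\Vert (1-c)a \Vert \le \epsilon$.
\end{proof}

Fix a dense sequence $(a_n)$ in the set of positive elements of $A$ of norm one.
The projections $e_n = \chi_{(1/2,1]}(a_n) \in \FF$ are nonzero and satisfy
$\Vert (1-c)e_n \Vert \le 2 \Vert (1-c)a_n \Vert$. By Lemma \ref{base},
\begin{equation}
\label{pib}
\inf_n \Vert (1-c)e_n \Vert = 0 \quad \text{for every positive } c \in \FF \text{ of norm one.}
\end{equation}

\begin{lem}
\label{proj}
Let $p \in \FF$ be a projection.
\begin{enumerate}
\item $p$ is the sum of two orthogonal projections $p',p''$ with $z(p') = z(p'') = z(p)$.
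\item $p$ is Murray-von Neumann equivalent to $z(p)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $p(\pi)$ has rank one on a nonmeagre set. Cutting $p$ down to the invariant Borel set
where this happens, we get a nonzero projection $q$ of rank at most one everywhere.
Pick $n$ with $\Vert (1-q)e_n \Vert < 1$. For almost all $\pi$, $q(\pi)$ is injective on the range
of $e_n(\pi)$, so $\pi((a_n-\frac12)_+)$ has rank at most one. This contradicts Lemma \ref{anti}.

Hence we may assume that $p(\pi)$ never has rank one. If $p(\pi) \ne 0$, then by irreducibility
some $p(\pi)\pi(a_k)p(\pi)$ is not a multiple of $p(\pi)$. So there are $k$ and a rational $t>0$ such that
$\chi_{(t,\infty)}(p(\pi)\pi(a_k)p(\pi))$ is different from $0$ and $p(\pi)$. Let $p'(\pi)$ be this projection
for the first such pair $(k,t)$ in a fixed enumeration, and let $p'(\pi)=0$ if $p(\pi) = 0$.
This rule is Borel and equivariant, which proves (1).

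Write $z = z(p)$. By (1) there are mutually orthogonal projections $p_1,p_2,\ldots \le p$ with $z(p_n) = z$.
Let $v_n(\pi)$ be the polar part of $p_n(\pi)\pi(a_k)e_n(\pi)$ for the first $k$ for which this operator is nonzero,
and $0$ if there is no such $k$. By irreducibility, $v_n \ne 0$ whenever $ze_n \ne 0$.
The element $x = \sum_n 2^{-n} v_n$ satisfies $px = x$ and $x^*x = \sum_n 4^{-n} v_n^* v_n$.
Let $s \le z$ be the support projection of $x^*x$.

If $f = z-s$ is nonzero, pick $n$ with $\Vert (1-f)e_n \Vert < 1$. Then $ze_n \ne 0$, so $v_n^*v_n$
is a nonzero projection below both $e_n$ and $1-f$. This contradicts the choice of $n$.
Thus $s = z$, and the polar part of $x$ maps $z$ into $p$. Since $p \le z$, assertion (2) follows.
\end{proof}

The following lemma is the main step. It enlarges a matrix algebra so that it reaches
under a prescribed projection. No approximation property of $A$ is needed.

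\begin{lem}
\label{step}
Let $N \cong \mat_n(\CC)$ be a subalgebra of $\FF$, let $p \in \FF$ be a nonzero projection and let $\epsilon > 0$.
There exist a subalgebra $N' \cong \mat_{2n^2}(\CC)$ of $\FF$ containing $N$, a central projection $z \in \FF$
and a nonzero projection $q \in zN'$ such that $\Vert (1-p)q \Vert < \epsilon$.
\end{lem}

\begin{proof}
Let $f$ be a nonzero projection and $x = x^*$. Among the spectral projections of $fxf$ in $f \FF f$
there is a nonzero one on which the compression of $x$ is as close to a scalar as we like.
Apply this repeatedly to a self-adjoint basis of $N$. We obtain nonzero projections
$p \ge f_1 \ge f_2 \ge \cdots$ and a state $\lambda$ on $N$ such that
$$\Vert f_k x f_k - \lambda(x) f_k \Vert \to 0 \quad \text{for every } x \in N.$$
Choose matrix units $w_{ij}$ of $N$ with $\lambda(w_{ij}) = \lambda_i \delta_{ij}$, numbered so that
$\lambda_i > 0$ exactly for $i \le m$. For $i \le m$ put $y_i = \lambda_i^{-1/2} w_{1i} f_k$.
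Then $\Vert y_i^* y_j - \delta_{ij} f_k \Vert \to 0$. Write $y$ for the row $(y_1,\ldots,y_m)$.
For large $k$ the matrix $y^*y$ is invertible in $\mat_m(f_k \FF f_k)$, and the entries
$s_i$ of $y(y^*y)^{-1/2}$ satisfy
$$s_i \in w_{11} \FF f_k, \qquad s_i^* s_j = \delta_{ij} f_k, \qquad \Vert s_i - y_i \Vert \to 0.$$
Put $v = \sum_{i \le m} \lambda_i^{1/2} w_{i1} s_i$, so that $v^*v = f_k$. We have
$f_k = \sum_i w_{i1} w_{1i} f_k$, and $\Vert w_{1i} f_k \Vert \to 0$ for $i > m$.
Therefore we can fix $k$ with $\Vert v - f_k \Vert < \epsilon$.

Let $z = z(f_k)$ and choose $f \le f_k$ with $z(f) = z(f_k-f) = z$. The nonzero projection
$q = vfv^*$ satisfies $\Vert (1-p)q \Vert < \epsilon$. It remains to find $N'$.

The projection $r = zw_{11} - \sum_{i \le m} s_i f s_i^*$ dominates $s_1(f_k-f)s_1^*$, so $z(r) = z$.
By Lemma \ref{proj}, $r$ is a sum of $2n-m$ projections equivalent to $f$. For the same reason
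$(1-z)w_{11}$ is a sum of $2n$ mutually equivalent projections. Hence there are matrix units
$g_{\alpha\beta} \in \FF$, $1 \le \alpha,\beta \le 2n$, with
$$\sum_\alpha g_{\alpha\alpha} = w_{11}, \qquad z g_{ij} = s_i f s_j^* \quad (i,j \le m).$$
The elements $w_{i1} g_{\alpha\beta} w_{1j}$ span an algebra $N' \cong \mat_{2n^2}(\CC)$ containing $N$, and
$$q = z \sum_{i,j \le m} (\lambda_i \lambda_j)^{1/2} w_{i1} g_{ij} w_{1j} \in zN'. \qedhere$$
\end{proof}

\begin{thm}
\label{car}
$\FF(A)$ has a large subalgebra isomorphic to $\mathcal{C}(\Omega) \otimes M_{2^\infty}$
for some compact metrizable $\Omega$.
\end{thm}

\begin{proof}
Let $(p_k)$ list each $e_n$ infinitely often. Start with $N_0 = \CC$. Lemma \ref{step} gives
an increasing sequence of matrix algebras $N_k$, central projections $z_k$ and nonzero projections
$q_k \in z_k N_k$ with $\Vert (1-p_k)q_k \Vert < 1/k$. The orders of the $N_k$ are powers of $2$,
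so they generate a copy of $M_{2^\infty}$. The $z_k$ generate a central subalgebra $\mathcal{C}(\Omega)$.
The algebra $D$ generated by both is a quotient of $\mathcal{C}(\Omega) \otimes M_{2^\infty}$.
Every nonzero ideal of this tensor product meets $\mathcal{C}(\Omega)$, so the quotient mapping is injective.
Finally, for positive $c$ of norm one,
$\Vert (1-c)q_k \Vert \le \Vert (1-c)p_k \Vert + 1/k$. So $D$ is large by \eqref{pib}.
\end{proof}

\section{Large subalgebras}
\label{large}

An inclusion $D \subseteq C$ is \textit{essential} if every unital completely positive mapping
on $C$ which is completely isometric on $D$ is completely isometric.
In this case $D$ and $C$ have the same injective envelope \cite{ham1}.

\begin{prop}
\label{restr}
Let $D$ be a large antiliminal subalgebra of a separable $C^\ast$-algebra $C$.
\begin{enumerate}
\item Almost every $\phi \in P(C)$ is the only state of $C$ which extends $\phi|_D$.
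\item Restriction is a homeomorphism between invariant dense $G_\delta$ subsets
of $\irr(C)$ and $\irr(D)$. In particular, $C$ and $D$ are generically isomorphic.
\item The inclusion $D \subseteq C$ is essential.
\end{enumerate}
\end{prop}

\begin{proof}
For positive contractions $c,d$ and a state $\psi$ we have
$$\psi(1-c) \le \Vert (1-c)d \Vert + \psi(1-d)^{1/2}.$$
So every slice of $S(C)$ contains a slice $S(d,\delta)$ with $d \in D$. Fix a metric on $S(C)$.
Write $W_n$ for the set of pure states of $C$ which lie in some slice $S(d,\delta)$ with $d \in D$
and diameter less than $1/n$. It is open in $P(C)$, and dense by Lemma \ref{std}.
If $\phi \in W = \bigcap_n W_n$ and $\psi|_D = \phi|_D$, then $\psi$ lies in the same slices, so $\psi = \phi$.
This proves (1).

We claim that the GNS representation $\pi_\phi$ is infinite-dimensional for almost all $\phi \in P(C)$.
The set where $\dim \pi_\phi \le n$ is closed. If it has an interior point, then by Lemma \ref{std} there is
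a nonzero ideal $J$ of $C$ whose irreducible representations all have dimension at most $n$.
Pick positive $c \in J$ and $d \in D$ of norm one with $\Vert d-cd \Vert < 1$.
The quotient mapping by $J$ is then not isometric on $D$, so $J \cap D$ contains a nonzero positive element.
It has rank at most $n$ in every irreducible representation of $C$, contrary to Lemma \ref{anti}.

Write $\ucp(C)$ for the compact metrizable space of unital completely positive mappings $C \to L(H)$,
with pointwise weak convergence. The restriction mapping $\rho \colon \ucp(C) \to \ucp(D)$ is continuous.
By compactness,
$$Z = \{\Phi \in \ucp(C) \colon \rho^{-1}(\rho(\Phi)) = \{\Phi\}\}$$
is a $G_\delta$ set and $\rho$ maps it homeomorphically onto its image. Put $X = Z \cap \irr(C)$.
If $\pi \in X$ and a unitary $u$ commutes with $\pi(D)$, then $u \pi u^* = \pi$, so $u$ is scalar.
Hence $\rho(X) \subseteq \irr(D)$. Being Polish, $\rho(X)$ is a $G_\delta$ set.
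Both $X$ and $\rho(X)$ are invariant. By Lemma \ref{std}, assertion (2) will follow if $X$ is faithful.

Let $G$ be a countable dense subgroup of the unitary group of $C$. For almost all $\phi \in P(C)$,
the representation $\pi_\phi$ can be realized on $H$ and $\phi(u^* \cdot u) \in W$ for all $u \in G$.
By Kadison's transitivity theorem, the unit vectors $\eta$ with $\omega_\eta \circ \pi_\phi \in W$ are then dense in the sphere.
If $\rho(\Phi) = \rho(\pi_\phi)$, then $\omega_\eta \circ \Phi = \omega_\eta \circ \pi_\phi$ for these $\eta$, so $\Phi = \pi_\phi$.
Thus $\pi_\phi \in X$ for a dense set of $\phi$, and $X$ is faithful.

Finally, let $\Phi \colon C \to L(K)$ be unital, completely positive, and completely isometric on $D$.
For $\pi \in X$, Arveson's extension theorem gives a unital completely positive $\Psi \colon L(K) \to L(H)$
with $\Psi \circ \Phi = \pi$ on $D$. Since $\pi \in Z$, this equality holds on $C$.
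As $X$ is faithful, $\Phi$ is completely isometric.
\end{proof}

The \textit{regular $\sigma$-completion} of $A$ is a $C^\ast$-algebra containing $A$ with the following properties,
which determine it up to isomorphism \cite{wri1,sw}.
Bounded increasing sequences have suprema. Every self-adjoint $x$ is the supremum of
$\{a \in A \colon a = a^* \le x\}$. No proper $C^\ast$-subalgebra containing $A$ is closed under suprema of bounded increasing sequences.
The next result is a generic counterpart of the Gelfand-Naimark theorem of \cite{fuji}.

\begin{prop}
\label{reg}
Let $A$ be separable and antiliminal. Then $\FF(A)$ is the regular $\sigma$-completion of $A$,
and the inclusion $A \subseteq \FF(A)$ is essential.
\end{prop}

\begin{proof}
By Lemma \ref{base}, Proposition \ref{restr} applies to $A \subseteq C$ for every separable $C$ between $A$ and $\FF$.
So the inclusion is essential. Let $x \in \FF$ be self-adjoint and let $y$ be an upper bound for the
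elements of $A$ below $x$. Take $C = C^*(A,x,y)$. For almost all $\phi \in P(C)$, uniqueness of the extension
and the Hahn-Banach theorem give
$$\phi(x) = \sup\{\phi(a) \colon a \in A, \ a \le x\} \le \phi(y).$$
Hence $x \le y$.

Let $\FF_0 \supseteq A$ be a subalgebra closed under suprema of bounded increasing sequences.
It contains the $e_n$ and the range projections of its elements. It suffices to approximate a projection
$p \in \FF$ within $\epsilon < 1$ by an element of $\FF_0$.
We use an elementary fact about two projections: if $\Vert (1-p)e \Vert < 1$, then the range
projection of $pe$ is $p - p \wedge (1-e)$, and its distance from $e$ is $\Vert (1-p)e \Vert$.

Define $q_1,q_2,\ldots$ recursively. Let $q_n$ be a nonzero projection in $\FF_0$, orthogonal to the previous ones, such that
\begin{equation}
\label{adm}
\Vert (1-p)q_n \Vert < 2^{-n}\epsilon, \qquad \Vert (1-e_n)q_n \Vert < \tfrac12.
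\end{equation}
If there is none, let $q_n = 0$. Then $r = \sum_n q_n \in \FF_0$ and $\Vert (1-p)r \Vert \le \epsilon$.
We are done if $p' = p \wedge (1-r)$ is zero.

Otherwise pick $n$ with $\Vert (1-p')e_n \Vert < \frac14$. Then
$\Vert q_n \Vert = \Vert (1-p')q_n \Vert < \frac34$, so $q_n = 0$. The range projection $f$ of $p'e_n$
satisfies $0 \ne f \le p'$ and $\Vert f-e_n \Vert < \frac14$. For small $\eta>0$ choose $m$ with $\Vert (1-f)e_m \Vert < \eta$.
The range projection $q$ of $(1-r)e_m$ belongs to $\FF_0$, is orthogonal to $r$, and is within $\eta$ of $e_m$.
So $q \ne 0$ and $\Vert (1-f)q \Vert < 2\eta$. If $\eta$ is small enough, $q$ satisfies \eqref{adm}. This contradicts $q_n = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $D \cong \mathcal{C}(\Omega) \otimes M_{2^\infty}$ be given by Theorem \ref{car}. Both $A$ and $D$
are large antiliminal subalgebras of the separable algebra $C^*(A,D) \subseteq \FF(A)$.
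By Proposition \ref{restr}, $A$ and $D$ are generically isomorphic.

If $X$ is an invariant dense subset of $\irr(A)$, then $X/U(H)$ is homeomorphic to a dense subspace of $\hat{A}$
by Lemmas \ref{std} and \ref{anti}. So $\ro(X/U(H)) \cong \ro(\hat{A})$, and (2) implies (1).
In particular, $\ro(\Omega) \cong \ro(\hat{A})$. Since
$$\irr(\mathcal{C}(\Omega) \otimes M_{2^\infty}) = \Omega \times \irr(M_{2^\infty}),$$
Theorem \ref{comm} now shows that (1) implies (2).

By Proposition \ref{reg}, (2) implies (3) and (3) implies (4). By Hamana's results \cite{ham2,ham3},
the central projections of the injective envelope of $A$ form a Boolean algebra isomorphic to $\ro(\hat{A})$.
Hence (4) implies (1). Finally, if $A$ is prime, then every nonempty open subset of $\hat{A}$ is dense,
so $\ro(\hat{A})$ has two elements.
\end{proof}

\section{Borel mappings into nuclear spectra}
\label{gap}

Theorem \ref{main1} shows that generic representations cannot distinguish two simple algebras.
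We use measures instead. Let a countable group $\Gamma$ act on a standard probability space $(Y,\mu)$, preserving $\mu$.
The action has \textit{spectral gap} if there are a finite set $\Sigma \subseteq \Gamma$ and $\kappa > 0$ such that
\begin{equation}
\label{poin}
\iint \Vert F(x)-F(y) \Vert^2 \, d\mu(x) d\mu(y) \le \kappa \sum_{s \in \Sigma} \int \Vert F(sx)-F(x) \Vert^2 \, d\mu(x)
\end{equation}
for every $F \in L^2(Y,\mu)$. Summing over coordinates, we get the same inequality for
functions with values in a finite-dimensional Hilbert space, with the same $\kappa$.

The next lemma extends the tail criterion of Powers \cite{pow} for UHF algebras.
Approximate diagonals were applied to pure states in a similar way in \cite{kos}.

\begin{lem}
\label{tail}
Let $A$ be separable and nuclear. There are completely positive contractions $T_n \colon A \to A$ such that
for all $\phi,\psi \in P(A)$,
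$$\lim_n \Vert (\phi-\psi) \circ T_n \Vert =
\begin{cases} 0 & \text{if } \phi \sim \psi, \\ 2 & \text{otherwise.} \end{cases}$$
\end{lem}

\begin{proof}
By Haagerup's theorem \cite[Theorem 3.1]{haa}, $A$ has a virtual diagonal in the weak$^\ast$ closed
convex hull of $\{x^* \otimes x \colon \Vert x \Vert \le 1\}$ in the bidual of the projective tensor square of $A$.
By the Hahn-Banach theorem and separability, there are finite sums $d_n = \sum_i x_{ni}^* \otimes x_{ni}$ such that
$$\sum_i \Vert x_{ni} \Vert^2 \le 1, \qquad \Big\Vert 1-\sum_i x_{ni}^* x_{ni} \Big\Vert \to 0, \qquad
\Vert a d_n - d_n a \Vert \to 0 \quad (a \in A).$$
Put $T_n(b) = \sum_i x_{ni}^* b x_{ni}$. Then $\Vert aT_n(b) - T_n(b)a \Vert \le \Vert ad_n - d_na \Vert \, \Vert b \Vert$.
If $\phi \sim \psi$, then $\psi = \phi(u^* \cdot u)$ for a unitary $u \in A$, so
$\Vert (\phi-\psi) \circ T_n \Vert \le \Vert ud_n - d_nu \Vert \to 0$.
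Otherwise $\phi \circ T_n$ and $\psi \circ T_n$ are sums of vector functionals of two disjoint
representations. The norm of their difference is then $\phi(T_n(1)) + \psi(T_n(1))$, which tends to $2$.
\end{proof}

\begin{thm}
\label{rigid}
Let $A$ be separable and nuclear, and let $\Gamma$ act on $(Y,\mu)$ with spectral gap.
Let $x \mapsto \psi_x$ be a Borel mapping $Y \to P(A)$ such that $\psi_{sx} \sim \psi_x$ for all
$s \in \Gamma$ and $\mu$-almost every $x$. Then there is a set of measure one on which all $\psi_x$ are equivalent.
\end{thm}

\begin{proof}
By nuclearity there are unital completely positive mappings $\alpha_k \colon A \to \mat_{m_k}(\CC)$ and
$\beta_k \colon \mat_{m_k}(\CC) \to A$ with $\beta_k(\alpha_k(a)) \to a$ for all $a \in A$. It follows that
$\Vert f \circ \beta_k \Vert \to \Vert f \Vert$ for every $f \in A^*$.

Fix $n$ and $k$, and let $\rho_x$ be the density matrix of $\psi_x \circ T_n \circ \beta_k$.
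Positive matrices $\rho,\rho'$ of trace at most one satisfy the Powers-St{\o}rmer inequalities \cite{ps}
$$\Vert \sqrt{\rho} - \sqrt{\rho'} \Vert_2^2 \le \Vert \rho - \rho' \Vert_1 \le 2 \Vert \sqrt{\rho} - \sqrt{\rho'} \Vert_2,$$
where the norms are the Hilbert-Schmidt norm and the trace norm. Apply \eqref{poin} to $F(x) = \sqrt{\rho_x}$.
We obtain
$$\iint \Vert \rho_x - \rho_y \Vert_1^2 \, d\mu(x) d\mu(y) \le 4\kappa \sum_{s \in \Sigma} \int \Vert \rho_{sx} - \rho_x \Vert_1 \, d\mu(x).$$
The constant does not depend on $m_k$. Letting $k \to \infty$, dominated convergence gives
$$\iint \Vert (\psi_x - \psi_y) \circ T_n \Vert^2 \, d\mu(x) d\mu(y) \le
4\kappa \sum_{s \in \Sigma} \int \Vert (\psi_{sx} - \psi_x) \circ T_n \Vert \, d\mu(x).$$
Now let $n \to \infty$. By Lemma \ref{tail}, the right-hand side tends to zero and the left-hand side tends to
$4\,(\mu \times \mu)\{(x,y) \colon \psi_x \not\sim \psi_y\}$. The assertion follows from Fubini's theorem.
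\end{proof}

\begin{cor}
\label{quot}
Let an infinite countable group $\Gamma$ act on a compact metrizable space $K$. Suppose that there is an
invariant probability measure for which the action is essentially free and has spectral gap.
If $\mathcal{C}(K) \rtimes_r \Gamma$ is a quotient of a separable $C^\ast$-algebra $B$, then
$\hat{B}$ is not Borel reducible to the spectrum of any separable nuclear $C^\ast$-algebra.
\end{cor}

\begin{proof}
Regard the states $\phi_x$ of Example \ref{cross} as pure states of $B$, for $x$ with trivial stabilizer.
If $f$ is a Borel reduction, Theorem \ref{rigid} applies to $\psi_x = f(\phi_x)$.
So a single orbit has measure one. But an infinite orbit carries no invariant probability measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We check the hypothesis of Corollary \ref{quot} in each case.

The group $\SL_3(\ZZ)$ is dense in $\SL_3(\ZZ_2)$. So its action by translations is free, minimal and
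ergodic for Haar measure. It has spectral gap because $\SL_3(\ZZ)$ has Kazhdan's property (T) \cite{bhv}.
The reduced crossed product of a free minimal action is simple \cite{as}. This proves (1).

Let $\Gamma$ be nonamenable, let $\Lambda$ be a finite subgroup, and give $K = \{\pm 1\}^{\Gamma/\Lambda}$ the uniform product measure.
The products of coordinates over nonempty finite sets form an orthonormal basis of $L^2(K) \ominus \CC$,
which $\Gamma$ permutes with finite stabilizers. This representation is contained in a multiple of the
regular one, so it has no almost invariant vectors. Hence the action has spectral gap.
It is essentially free if every element other than $1$ moves infinitely many cosets.

For $\Lambda = 1$ the algebra $\mathcal{C}(K) \rtimes_r \Gamma$ is a quotient of $C^*((\ZZ/2) \wr \Gamma)$, which proves (3).

For (2) take $\Gamma = \langle a,b \mid b^3 = 1 \rangle$ and $\Lambda = \langle b \rangle$. Since $\Lambda$ is a free factor,
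an element other than $1$ fixes at most one coset. The coordinate function $t$ at the coset $\Lambda$
commutes with $b$, so $(tb)^3 = t$. Therefore the two unitaries $a$ and $tb$ generate $\mathcal{C}(K) \rtimes_r \Gamma$,
which is thus a quotient of $C^*(F_n)$ for $2 \le n \le \infty$.
\end{proof}

\section{Comments on numerical invariants}
\label{comments}

Sequences modulo $\ell^2$ can be coded by product states of $M_{2^\infty}$; see \cite{far}.
The proof of Theorem \ref{rigid} also uses the geometry of Hilbert space. One may therefore ask whether
all points of a nuclear algebra can be classified by sequences modulo $\ell^2$. They cannot.
The following argument refines the turbulence arguments of \cite{klp,far} by noting that
nearby equivalent states are joined by paths of bounded length.

\begin{prop}
Let $A$ be separable and prime, and let $1 \le p \le \infty$. Let $f \colon P(A) \to \RR^\NN$ be a Borel mapping
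such that $f(\phi)-f(\psi) \in \ell^p$ whenever $\phi \sim \psi$. Then $f$ is constant modulo $\ell^p$ on a comeagre set.
\end{prop}

\begin{proof}
Write $d(\phi,\psi) = \Vert f(\phi)-f(\psi) \Vert_p \in [0,\infty]$ and $u\phi = \phi(u^* \cdot u)$ for $u \in U(A)$.
By Baire's theorem there are $K > 0$, a nonempty open $O \subseteq U(A)$ and a set $V = S(h,\delta) \cap P(A)$
such that $d(u\phi,\phi) \le K$ for almost all $(u,\phi) \in O \times V$. By the Kuratowski-Ulam theorem,
there is a comeagre $W \subseteq V$ such that for each $\phi \in W$ this holds for almost all $u \in O$.
We may assume that $f$ is continuous on $W$.

There is $\gamma > 0$ such that $Ov \cap O \ne \emptyset$ whenever $\Vert v-1 \Vert < \gamma$.
For such $v$, if $\phi$ and $v\phi$ lie in $W$, then for a suitable $u$ both are within $d$-distance $K$ of $uv\phi$.
Hence $d(\phi,v\phi) \le 2K$.

Let $G$ be a countable dense subgroup of $U(A)$ and $V' = S(h,\delta/4) \cap P(A)$.
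Since $A$ is primitive, almost all $G$-orbits in $P(A)$ are dense. So we can pick
$\phi \in V'$ such that $G\phi$ is dense and $G\phi \cap V \subseteq W$. Let $\psi \in G\phi \cap V'$.
Represent $\phi,\psi$ by unit vectors $\xi,\eta$ of $\pi_\phi$ with $\langle \xi,\eta \rangle \ge 0$.
A convex combination $\zeta$ of $\xi$ and $\eta$ satisfies $\Vert \zeta \Vert^2 \ge \frac12$ and
$\langle \pi_\phi(1-h)\zeta,\zeta \rangle < \delta/4$. So the states along the shortest arc from $\xi$ to $\eta$ lie in $V$.
This arc has length at most $\pi/2$. By Kadison's transitivity theorem, $\phi$ and $\psi$ are joined by a chain of $m$ steps
in $G\phi \cap V$, each given by a unitary within $\gamma$ of $1$, where $m$ depends only on $\gamma$.
Thus $d(\phi,\psi) \le 2Km$.

The function $d(\phi,\cdot)$ is lower semicontinuous on $W$, so this bound holds on all of $W \cap V'$.
The $G$-translates of $W \cap V'$ cover a comeagre set.
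\end{proof}

If $A$ is also antiliminal, then every equivalence class in $P(A)$ is meagre \cite{klp}.
So such an $f$ is never a complete invariant, even after a meagre set is removed.

Our results give a complete picture up to meagre sets, but only the first distinction between whole spectra.
We do not know how many Borel isomorphism types of spectra there are outside type I.
By Theorem \ref{main2}, a countable group $\Gamma$ is amenable exactly when the dual of $(\ZZ/2) \wr \Gamma$
is Borel reducible to a nuclear spectrum. We do not know whether the dual of $\Gamma$ itself suffices here,
nor on which side the spectrum of $C^*_r(F_2)$ lies.
Finally, we have not considered bijections which preserve the quotient $\sigma$-algebras without being induced
by Borel mappings.

\begin{thebibliography}{99}

\bibitem{aw} C. Akemann, N. Weaver, Consistency of a counterexample to Naimark's problem,
Proc. Natl. Acad. Sci. USA 101 (2004), 7522--7525.

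\bibitem{as} R. J. Archbold, J. S. Spielberg, Topologically free actions and ideals in discrete
$C^*$-dynamical systems, Proc. Edinburgh Math. Soc. 37 (1994), 119--124.

\bibitem{bhv} B. Bekka, P. de la Harpe, A. Valette, Kazhdan's Property (T), Cambridge Univ. Press, 2008.

\bibitem{choi} M.-D. Choi, The full $C^*$-algebra of the free group on two generators,
Pacific J. Math. 87 (1980), 41--48.

\bibitem{cim} J. Cimpri\v{c}, A representation theorem for archimedean quadratic modules on $\ast$-rings,
Canad. Math. Bull. 52 (2009), 39--52.

\bibitem{dix} J. Dixmier, $C^*$-algebras, North-Holland, 1977.

\bibitem{eff} E. G. Effros, Classifying the unclassifiables, Contemp. Math. 449 (2008), 137--147.

\bibitem{ell} G. A. Elliott, The Mackey-Borel structure on the spectrum of an approximately
finite-dimensional separable $C^*$-algebra, Trans. Amer. Math. Soc. 233 (1977), 59--68.

\bibitem{far} I. Farah, A dichotomy for the Mackey Borel structure,
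Proceedings of the 11th Asian Logic Conference, World Scientific, 2012, 86--93.

\bibitem{fuji} I. Fujimoto, A Gelfand-Naimark theorem for $C^*$-algebras, Pacific J. Math. 184 (1998), 95--119.

\bibitem{gli} J. Glimm, Type I $C^*$-algebras, Ann. of Math. 73 (1961), 572--612.

\bibitem{haa} U. Haagerup, All nuclear $C^*$-algebras are amenable, Invent. Math. 74 (1983), 305--319.

\bibitem{ham1} M. Hamana, Injective envelopes of $C^*$-algebras, J. Math. Soc. Japan 31 (1979), 181--197.

\bibitem{ham2} M. Hamana, Regular embeddings of $C^*$-algebras in monotone complete $C^*$-algebras,
J. Math. Soc. Japan 33 (1981), 159--183.

\bibitem{ham3} M. Hamana, The centre of the regular monotone completion of a $C^*$-algebra,
J. London Math. Soc. (2) 26 (1982), 522--530.

\bibitem{hk} G. Hjorth, A. S. Kechris, Rigidity theorems for actions of product groups and
countable Borel equivalence relations, Mem. Amer. Math. Soc. 177 (2005), no. 833.

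\bibitem{js} V. F. R. Jones, K. Schmidt, Asymptotically invariant sequences and approximate finiteness,
Amer. J. Math. 109 (1987), 91--114.

\bibitem{kec} A. S. Kechris, Classical Descriptive Set Theory, Springer, 1995.

\bibitem{klp} D. Kerr, H. Li, M. Pichot, Turbulence, representations, and trace-preserving actions,
Proc. London Math. Soc. (3) 100 (2010), 459--484.

\bibitem{kos} A. Kishimoto, N. Ozawa, S. Sakai, Homogeneity of the pure state space of a separable
$C^*$-algebra, Canad. Math. Bull. 46 (2003), 365--372.

\bibitem{ped} G. K. Pedersen, $C^*$-algebras and their Automorphism Groups, Academic Press, 1979.

\bibitem{pow} R. T. Powers, Representations of uniformly hyperfinite algebras and their associated
von Neumann rings, Ann. of Math. 86 (1967), 138--171.

\bibitem{ps} R. T. Powers, E. St{\o}rmer, Free states of the canonical anticommutation relations,
Comm. Math. Phys. 16 (1970), 1--33.

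\bibitem{sw} K. Sait\^o, J. D. M. Wright, Monotone Complete $C^*$-algebras and Generic Dynamics, Springer, 2015.

\bibitem{sww} D. Sullivan, B. Weiss, J. D. M. Wright, Generic dynamics and monotone complete $C^*$-algebras,
Trans. Amer. Math. Soc. 295 (1986), 795--809.

\bibitem{tan} R. Tanaka, A separably representable counterexample to Naimark's problem in ZFC, arXiv:2609.26930.

\bibitem{tho} S. Thomas, A descriptive view of unitary group representations,
J. Eur. Math. Soc. 17 (2015), 1761--1787.

\bibitem{wri1} J. D. M. Wright, Regular $\sigma$-completions of $C^*$-algebras,
J. London Math. Soc. (2) 12 (1976), 299--309.

\bibitem{wri2} J. D. M. Wright, Wild $AW^*$-factors and Kaplansky-Rickart algebras,
J. London Math. Soc. (2) 13 (1976), 83--89.

\end{thebibliography}

\end{document}
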